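# The free energy of a macroscopic number of non-intersecting log-gamma polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the quenched free energy of order $N$ non-intersecting log-gamma polymers in a rectangle with sides of order $N$, at every temperature. Equivalently, we compute the free energy of lozenge tilings of an arbitrary hexagon with independent Gamma weights. We prove the limit shape and the variational principle conjectured by Johnston and O'Connell. We also determine both the shape and the surface tension, in terms of one linear integral equation.

## 1. Introduction

### 1.1 The problem

Fix $\mu>0$. Let $\omega(i,j)$ be independent, with $1/\omega(i,j)$ Gamma distributed with shape $\mu$. Consider $k$-tuples of vertex-disjoint up-right paths from $(1,1),\dots,(1,k)$ to $(n,m-k+1),\dots,(n,m)$. Let $\tau(k;n,m)$ be the sum, over these tuples, of the product of the weights visited, with $\tau(0;n,m)=1$.

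Recording the unvisited vertices gives the standard bijection with boxed plane partitions:
$$\frac{\tau(k;n,m)}{\prod_{i\le n,\,j\le m}\omega(i,j)}=\sum_a\ \prod_{i\le n-k,\ j\le m-k}\omega(i+a_{ij},\,j+k-a_{ij})^{-1}.\tag{1.1}$$
Here $a_{ij}\in\{0,\dots,k\}$ is nondecreasing in $i$ and nonincreasing in $j$. The right side is the partition function of lozenge tilings of the $k\times(n-k)\times(m-k)$ hexagon, with i.i.d. Gamma weights on one type of lozenge.

For $1\le i\le j\le N$ put
$$\varphi_N(i,j)=\log\frac{\tau(i;N-j+i,N)}{\tau(i-1;N-j+i,N)},$$
and use the transposed definition for $i>j$. Orient the edges of $\mathbb Z^2$ east (direction 1) and north (direction 2), and let $\nabla_e$ be the increment along an edge $e$. By the geometric RSK correspondence ([COSZ], [OSZ, Cor. 3.3]), $\varphi_N$ has density
$$\Gamma(\mu)^{-N^2}\exp\Big(-\sum_e e^{\nabla_e\varphi}-\mu\sum_i\varphi(i,i)-e^{-\varphi(N,N)}\Big).\tag{1.2}$$

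To define the surface tension, let the *$L$-cell* have vertex set $\{0,\dots,L\}^2$ and the $2L^2$ edges that start in $\{0,\dots,L-1\}^2$. For a function $\eta$ on these edges put
$$Y_L(\eta)=\log\int\exp\Big(-\sum_e e^{\eta_e+\nabla_e x}\Big)dx,$$
where $x$ vanishes on the boundary of the cell. For $u\in\mathbb R^2$, let $\eta^u$ equal $u_i$ on edges of direction $i$, and set $\sigma_L(u)=-L^{-2}Y_L(\eta^u)$. The surface tension is $\sigma=\lim_L\sigma_L$.

Johnston and O'Connell [JO, §1.4] conjectured that $\varphi_N/N$ converges to the minimizer of
$$\mathcal E[g]=\int_{[0,1]^2}\sigma(\nabla g)+\mu\int_0^1g(s,s)\,ds,\qquad g(1,1)=0,$$
and that integrals of this minimizer along diagonals give the limit of $N^{-2}\log\tau$.

### 1.2 Previous results

Seppäläinen [Se] found the free energy of one path. For the square it is $-2\psi(\mu/2)$, where $\psi=\Gamma'/\Gamma$. Johnston and O'Connell [JO] proved that for fixed $k$ the free energy is $k$ times that of one path, and that $N^2$ is the correct scale when $k$ is of order $N$. They also described the degenerations $\mu\to0$ and $\mu\to\infty$, the first of which gives the Marchenko–Pastur law. Their variational description is formal. The theory of gradient interfaces in [FS, DGI] assumes a uniformly convex potential and gives no formula for $\sigma$.

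For dimers with random weights, the papers [BPZ, Z, MT] treat disorder that is constant along lines. Duits and Van Peski [DV] treat an Aztec diamond with independent Gamma weights, whose partition function is a product of independent variables. The paper [KPZ] estimates the high-index curves of the KPZ line ensemble. A finite density of non-crossing continuum polymers was studied by the non-rigorous replica method in [EK].

To my knowledge, the limit in Theorem B below was not known for any $\mu$ and any $0<k<\min(n,m)$.

### 1.3 New results

For $B>0$ there is a unique continuous probability density $\rho_B$ on $[-B,B]$, and a unique constant $R(B)$, such that
$$\int_{-B}^B\operatorname{Re}\psi\big(1+i(\lambda-\lambda')\big)\rho_B(\lambda')\,d\lambda'-\pi\rho_B(\lambda)=R(B),\qquad|\lambda|\le B.\tag{1.3}$$
On $\mathbb H=\{(\theta,B):\theta\in\mathbb R,\ B>0\}$ define
$$W(\theta,B)=\int\log\big|\Gamma(|\theta|+i\lambda)\big|\,\rho_B(\lambda)\,d\lambda-|\theta|R(B),\qquad w=\partial_\theta W.$$
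Section 2 shows that these objects exist and that $W$ is real analytic.

**Theorem A (surface tension).** The limit $\sigma=\lim\sigma_L$ exists. The map $(\theta,B)\mapsto(R-w,R+w)$ is a bijection from $\mathbb H$ to $\mathbb R^2$, and
$$\sigma(R-w,R+w)=\theta w-W.$$

**Theorem B (free energy).** For real $0<k<\min(n,m)$, the function
$$\Phi(\theta,B)=(2k-n-m)R(B)-n\,w(\theta,B)-m\,w(\mu-\theta,B)$$
has exactly one critical point in $\mathbb H$. Let $X(k,n,m)$ be the critical value. Then, almost surely,
$$\lim_{N\to\infty}\frac1{N^2}\log\tau\big(\lfloor kN\rfloor;\lfloor nN\rfloor,\lfloor mN\rfloor\big)=\int_0^kX(k',n,m)\,dk'.$$

For the square, the critical value is
$$X(k,1,1)=2\max_{B>0}\Big[kR(B)-\int\operatorname{Re}\psi(\tfrac\mu2+i\lambda)\,\rho_B(\lambda)\,d\lambda\Big].\tag{1.4}$$

Put $\xi(s,t)=\xi(t,s)=X(s,1-t+s,1)$ for $0<s\le t<1$. Let $\mathcal A$ be the class of bounded continuous functions in $W^{1,1}((0,1)^2)$ that tend to $0$ at $(1,1)$.

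**Theorem C (the Johnston–O'Connell conjecture).** The function $\xi$ is the unique minimizer of $\mathcal E$ on $\mathcal A$. For every $(s,t)\in(0,1)^2$,
$$\mathbb E\,\big|N^{-1}\varphi_N(\lceil sN\rceil,\lceil tN\rceil)-\xi(s,t)\big|\to0.$$

The limit shape here is that of the interface $\varphi_N$. We do not treat the height function of the random tiling.

### 1.4 Method

One step resembles the approach of Bufetov, Petrov and Zografos [BPZ], who average over the disorder on the Fourier side. In their model each independent layer of disorder multiplies the annealed Schur generating function by one explicit factor. Many layers give a power of that factor, and the macroscopic behaviour is read from its exponential growth rate.

For our two-dimensional disorder, Whittaker functions replace Schur functions, and the one-layer factor is a product of Gamma functions. Whereas [BPZ] uses differential operators, we insert the power of this factor into Parseval's identity. This equates the partition function of an interface on a thin cylinder with a positive mean-field integral, whose growth rate determines $\sigma$.

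Three ideas are borrowed:

- A linearly varying pressure is Spohn's device for the classical Toda chain [Sp].
- The superposition in Lemma 2 follows Buyarov and Rakhmanov [BR].
- Describing the shape by critical points is in the spirit of Kenyon and Prause [KP].

The operator in (1.3) also appears in Sutherland's asymptotic Bethe ansatz for the quantum Toda lattice [Su]. We do not use that ansatz.

Constants $C$ may change from line to line. They never depend on the size parameters.

## 2. The integral equation

Put $\kappa(\lambda)=\operatorname{Re}\psi(1+i\lambda)$ and $Kf=\kappa*f-\pi f$. Let $c_a(\lambda)=a/(\pi(a^2+\lambda^2))$ be the Cauchy density. For $a>0$,
$$\operatorname{Re}\psi(a+i\lambda)=\psi(1)+\sum_{j\ge0}\Big(\frac1{j+1}-\pi c_{a+j}(\lambda)\Big),$$
which increases in $|\lambda|$. The $c_a$ are positive definite and form a convolution semigroup. Hence, for bounded compactly supported $f$,
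$$c_a*Kf=\operatorname{Re}\psi(a+i\,\cdot)*f,\qquad c_1*Kf=Kf+\pi f,\tag{2.1}$$
$$\langle f,Kf\rangle\le-\pi\|f\|_2^2\quad\text{if }\textstyle\int f=0.\tag{2.2}$$

**Existence.** With $g(x)=B\rho_B(Bx)$, equation (1.3) becomes
$$B\int_{-1}^1\kappa(B(x-y))g(y)\,dy-\pi g(x)=BR,\qquad\int_{-1}^1g=1.$$
This is a Fredholm system of index zero for $(g,BR)$. It is injective for $B>0$ by (2.2), and by inspection for $B=0$. So it has a unique solution, which is even in $x$ and analytic in $(x,B)$ up to $B=0$. At $B=0$ we have $g=1/2$ and $BR=-\pi/2$. Therefore
$$R=-\frac{\pi}{2B}+O(1),\qquad R'=\frac\pi{2B^2}+O(1)\qquad(B\to0).$$
By (2.2), $R(B)$ is the maximum of $\langle f,Kf\rangle$ over functions of mass one on $[-B,B]$. So $R$ is nondecreasing, and testing with the uniform density shows that $R(B)\to\infty$ as $B\to\infty$.

**Positivity.** We use the following maximum principle. Let $F$ be locally bounded with at most logarithmic growth. Suppose that $F\ge0$ on $[-B,B]$, that $F=c_1*F$ outside this interval, and that $\liminf_{|y|\to\infty}F(y)\ge0$. Then $F\ge0$. Indeed, a negative infimum of $F$ would be attained by the continuous function $c_1*F$, whereas $c_1*F>\inf F$ everywhere.

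Extend $\rho_B$ by zero and put $U_B=K\rho_B-R(B)$. This function vanishes on $[-B,B]$ and equals $\log|y|-R(B)+o(1)$ at infinity. By (2.1), $c_1*U_B-U_B=\pi\rho_B$. The maximum principle gives $U_B\ge0$, and also $U_B-U_{B'}\ge0$ for $B<B'$.

Thus on $[-B,B]$ the function $\pi\rho_B=c_1*U_B$ is positive and nonincreasing in $B$. Put $r=\rho_B(B)>0$. Differentiating $\int\rho_B=1$ gives $\int_{-B}^B|\partial_B\rho_B|=2r$. So for continuous even $F$,
$$\frac d{dB}\int F\rho_B=\int_{-B}^B\big(F(B)-F(\lambda)\big)\,|\partial_B\rho_B(\lambda)|\,d\lambda.\tag{2.3}$$

As a distribution, $\partial_B\rho_B$ is $r(\delta_B+\delta_{-B})$ plus a function. It has mass zero, and $K\partial_B\rho_B=R'$ on $(-B,B)$. Integrate this identity against $\rho_B$ and use $\kappa*\rho_B=R+\pi\rho_B$ on $[-B,B]$. The result is $R'=2\pi r^2>0$.

Define
$$S=-\partial_BW/R',\qquad T=\partial_\theta S=-\partial_Bw/R',\qquad v=\partial_\theta w.$$
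Write $\zeta=(\theta,B)$. We often suppress the argument $B$.

**Lemma 1.**

(a) $W$ is real analytic on $\mathbb H$ and even in $\theta$. The operator $\mathcal L=\partial_\theta^2+\partial_B^2-(R''/R')\partial_B$ annihilates $R$, $W$ and $w$. Consequently $\partial_BS=v/R'$ and $\partial_BT=\partial_\theta v/R'$.

(b) $v>0$. For $\theta>0$ we have $\partial_\theta v<0$ and $0\le T\le1$. Also $R+|w|\le C+\log(1+|\zeta|)$.

(c) As $B\to0$, locally uniformly in $\theta\neq0$,
$$S=|\theta|+O(B^2),\qquad T=\operatorname{sgn}\theta+O(B^2),\qquad v\to\psi'(|\theta|).$$
As $\zeta\to0$, $S\to0$ and $v\to\infty$. Everywhere, $S>|\theta|$.

(d) As $|\zeta|\to\infty$,
$$v(\theta-\mu)/v(\theta)=1+O(1/|\zeta|),\qquad T(\theta-\mu)-T(\theta)=O(1/|\zeta|).$$

*Proof.* (a) For $\theta>0$, (2.1) gives
$$w(\theta,B)=\int\operatorname{Re}\psi(\theta+i\lambda)\rho_B\,d\lambda-R=\frac{2\theta}\pi\int_B^\infty\frac{U_B(y)}{\theta^2+y^2}\,dy.\tag{2.4}$$
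The last expression is odd in $\theta$. It is analytic on $\mathbb H$, as one sees by substituting $y=B+s$. The function $W$ is continuous and even in $\theta$, and $W(0,B)$ is analytic in $B$. So $W$ is analytic.

In the even distribution $(\partial_B^2-\partial_\lambda^2)\rho_B$, the derivatives of $\delta_{\pm B}$ cancel. Subtract the multiple $a\,\partial_B\rho_B$ that removes the atoms. What remains is a bounded function $f$ on $[-B,B]$ of mass zero, with $Kf=R''-aR'$ on $(-B,B)$. By (2.2), $f=0$, and so $a=R''/R'$.

Now test against $\log|\Gamma(\theta+i\lambda)|$, which is harmonic in $(\theta,\lambda)$. This gives $\mathcal LW=0$ for $\theta>0$, and hence everywhere. The other assertions follow by differentiation.

(b) $U_B$ is nondecreasing on $[0,\infty)$, because $U_B\ge0$ and $\kappa$ increases in $|\lambda|$. Integrating (2.4) by parts and differentiating gives
$$v=\frac2\pi\int_{[B,\infty)}\frac{y\,dU_B(y)}{\theta^2+y^2}.\tag{2.5}$$
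This proves the claims about $v$. For $\theta>0$, $w$ is nonincreasing in $B$ because $U_B$ is, while $w+R$ is increasing in $B$ by (2.3). These two facts give $0\le T\le1$. The last bound follows from (2.4) and $\operatorname{Re}\psi(z)\le\operatorname{Re}\psi(1+z)\le C+\log(1+|z|)$ for $\operatorname{Re}z>0$.

(c) For $\theta>0$, the function $W+\theta R$ is analytic up to $B=0$, where it equals $\log\Gamma(\theta)$. Since $1/R'=O(B^2)$, this gives the displayed estimates. The limits at $\zeta=0$ follow from $|\partial_\theta S|\le1$ and the monotonicity of $v$ in $|\theta|$. Finally, $S>|\theta|$ because $\partial_BS>0$.

(d) For $y\ge B$,
$$\frac{(\theta-\mu)^2+y^2}{\theta^2+y^2}=1+O(1/|\zeta|),\qquad\frac{|\zeta|^2+y^2}{\theta^2+y^2}\le2.$$
The claim for $v$ follows from (2.5). By (2.4) and the monotonicity of $U_B$ in $B$, the function $D(\theta)=T(\theta)/\theta$ is a limit of integrals of $(\theta^2+y^2)^{-1}$ against positive measures on $[B,\infty)$. Hence
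$$D(\theta-\mu)=D(\theta)\big(1+O(1/|\zeta|)\big),\qquad 0\le D(\theta)\le2D(|\zeta|)\le2/|\zeta|.$$
The claim for $T$ follows. ∎

**Lemma 2.** Fix $b>0$. Put $\ell(\lambda)=\log|\Gamma(b+i\lambda)|$ and $P(B)=(S(b,B)-b)/2$. Then $P$ is an increasing bijection of $(0,\infty)$. The function
$$f_B=\int_0^B\rho_{B'}\,dP(B')$$
is continuous, nonnegative, supported on $[-B,B]$, and has mass $P(B)$. The function $\ell+2Kf_B$ attains its maximum over $\mathbb R$ at every point of $[-B,B]$. Moreover,
$$\int\ell f_B+\langle f_B,Kf_B\rangle=\int_0^B(SR+W)(b,B')\,dP(B').\tag{2.6}$$

*Proof.* We have $P(0+)=0$ and $P'=v/(2R')>0$, with $P'=O(B^2)$ near $0$. This gives the convergence of the integrals below and the elementary properties of $f_B$. By the symmetry of $K$ and the definition of $S$,
$$\langle\rho_B,K\rho_{B'}\rangle=R(\max(B,B')),\qquad\frac d{dB}\int\ell\rho_B=-2PR'.$$
The first identity gives (2.6), since $\int\ell\rho_B+2PR=SR+W$.

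Consider the continuous even function
$$F(\lambda)=\ell(\lambda)-\ell(0)+2\int_0^{|\lambda|}U_{B'}(\lambda)\,dP(B').$$
It satisfies $F(0)=0$ and
$$\int F\rho_B=\int\ell\rho_B-\ell(0)+2\int_0^B\big(R(B)-R(B')\big)dP(B').$$
The derivative of the right side in $B$ is zero. Suppose $F$ were not identically zero on some $[0,B_0]$. Taking $B$ to be the smallest maximizer of $|F|$ on that interval would make (2.3) nonzero. Hence $F\equiv0$.

If $P$ were bounded, $F\equiv0$ would give $-\ell(\lambda)=O(\log|\lambda|)$. But $-\ell(\lambda)\sim\pi|\lambda|/2$, so $P$ is unbounded. Finally, $F\equiv0$ gives
$$\ell+2Kf_B=\ell(0)+2\int_0^BR\,dP-2\int_B^\infty U_{B'}\,dP(B').$$
The last integral is nonnegative and vanishes on $[-B,B]$. ∎

## 3. Thermodynamic limits

Let $G$ be a finite connected oriented graph with *currents* $J_e>0$ on its edges. Put
$$Z_G(J)=\int\exp\sum_e\big(J_e\nabla_e\varphi-e^{\nabla_e\varphi}\big)\,d\varphi,$$
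where $\varphi$ is fixed at one vertex. This depends on $J$ only through its divergence.

Let $\beta(J)=(1+J)|\log J|$. Both the integral and the supremum of $\eta\mapsto e^{J\eta-e^\eta}$ are at most $e^{\beta(J)}$. So for vertex-disjoint connected subgraphs $G_i$,
$$\log Z_G\le\sum_i\log Z_{G_i}+\sum_{e\notin\bigcup G_i}\beta(J_e).\tag{3.1}$$
To see this, contract the $G_i$, integrate over the edges of a spanning tree, and bound the other edge factors by their suprema. We call this argument the *tree bound*.

By Prékopa's theorem (marginals of log-concave functions are log-concave), $Y_L$ is concave and $\sigma_L$ is convex. For a constant current $J=(J_1,J_2)$ on the cell, $\sum_eJ_e\nabla_ex=0$. The tree bound therefore gives
$$\hat Y_L(\eta):=Y_L(\eta)+\sum_eJ_e\eta_e\le L^2\big(\beta(J_1)+\beta(J_2)\big).$$
Restricting $x$ to values in $[0,1]$ gives a bound in the other direction. Together,
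$$J\cdot u-\beta(J_1)-\beta(J_2)\le\sigma_L(u)\le e^{u_1+1}+e^{u_2+1}.\tag{3.2}$$

Hence $(\sigma_L)$ is precompact for locally uniform convergence. **Until Theorem A is proved, $\sigma$ denotes any subsequential limit.** It is symmetric and satisfies (3.2). In particular $\sigma(u)\ge u_1+u_2$. Its Legendre transform $\sigma^*(J)=\sup_u(J\cdot u-\sigma(u))$ satisfies
$$-\sigma(0)\le\sigma^*(J)\le\beta(J_1)+\beta(J_2)$$
on $(0,\infty)^2$, and is therefore continuous there.

**Lemma 3.** Let $Z_M(J)$ be the partition function of the $M\times M$ box with constant current $J\in(0,\infty)^2$. Then $\limsup_M M^{-2}\log Z_M(J)\le\sigma^*(J)$.

*Proof.* Let $H=\sum_e(e^{\nabla_e\varphi}-J_e\nabla_e\varphi)$, and take expectations under the density proportional to $e^{-H}$. Convexity and integration by parts give
$$\mathbb EH\le H(0)+\mathbb E\sum_z\varphi(z)\,\partial H/\partial\varphi(z)\le3M^2.$$
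Hence $\sum_e\mathbb E|\nabla_e\varphi|\le CM^2$. Put $\bar\varphi=\mathbb E\varphi$.

Fix $L$. For a shift $a\in(\mathbb Z/L)^2$, let $\mathcal G_a$ be the grid formed by the lines $z_1\equiv a_1$ and $z_2\equiv a_2$ in the box. The restriction of $\varphi$ to $\mathcal G_a$, modulo constants, has a log-concave density $f$. By Jensen's inequality, $-\log f(\bar\varphi)$ is at most the entropy of $f$. Use the increments along a spanning tree of $\mathcal G_a$ as coordinates. A real random variable $Y$ has entropy at most $\log2+\mathbb E|Y|$, so
$$-\log f(\bar\varphi)\le\sum_{e\in\mathcal G_a}\big(\log2+\mathbb E|\nabla_e\varphi|\big).$$
The average of the right side over $a$ is at most $CM^2/L$.

Now $Z_Mf(\bar\varphi)$ is the partition function with $\varphi=\bar\varphi$ imposed on $\mathcal G_a$, and it factorizes. A complete cell with corner $z$ contributes $\exp\hat Y_L(\eta^z)$, where $\eta^z$ is $\nabla\bar\varphi$ on that cell. The remaining edges contribute at most $e^{CLM}$, by the tree bound. Averaging over $a$ gives
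$$\log Z_M\le L^{-2}\sum_{z\in I}\hat Y_L(\eta^z)+CM^2/L+CLM,$$
where $I$ is the set of corners of all cells contained in the box.

Let $\chi(z)=\min(1,\operatorname{dist}(z,\mathbb Z^2\setminus I)/\sqrt M)$ and $\bar\eta=\sum_z\chi(z)\eta^z/\sum_z\chi(z)$. Note that $\sum\chi\sim M^2$. Since $\hat Y_L$ is concave and bounded above,
$$\sum_{z\in I}\hat Y_L(\eta^z)\le\Big(\sum\chi\Big)\hat Y_L(\bar\eta)+o(M^2).$$
The bound $\sum_e|\nabla_e\bar\varphi|\le CM^2$ gives $|\bar\eta_e|\le C$. It also gives $|\bar\eta_e-\bar\eta_{e'}|\le CL/\sqrt M$ for parallel edges $e,e'$. So every limit point of $\bar\eta$ is some $\eta^u$ with $|u|\le C$. Thus
$$\limsup_MM^{-2}\log Z_M\le\sup_{|u|\le C}\big(J\cdot u-\sigma_L(u)\big)+C/L.$$
Let $L\to\infty$ along the chosen subsequence. ∎

Now let $G_N$ be connected graphs with $V_N\to\infty$ vertices. Assume that each is an induced subgraph of $\mathbb Z^2$, or two such subgraphs glued at boundary vertices, and that there are $o(V_N)$ boundary vertices. We say that edge functions on $G_N$ *converge locally* to a random vector $\mathbf a\in\mathbb R^2$ if the following holds. On every fixed-size box around a uniformly random vertex, they converge in law to the function equal to $\mathbf a_i$ in direction $i$.

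**Lemma 4.** Suppose that currents $J^N$ converge locally to $\mathbf J\in(0,\infty)^2$, and that $\beta(J^N_e)$ is uniformly integrable for a uniformly random edge $e$.

(a) We have $\limsup V_N^{-1}\log Z_{G_N}(J^N)\le\mathbb E\sigma^*(\mathbf J)$.

(b) Suppose also that $J^N$ is divergence free at all but $o(V_N)$ vertices. Let $g_N$ be functions with uniformly bounded increments such that $(J^N,\nabla g_N)$ converges locally and jointly to $(\mathbf J,\mathbf u)$. Then
$$\liminf V_N^{-1}\log Z_{G_N}(J^N)\ge\mathbb E[\mathbf J\cdot\mathbf u-\sigma(\mathbf u)].$$

*Proof.* (a) Apply (3.1) to the complete boxes of a randomly shifted tiling by $M\times M$ boxes. The logarithm of a box partition function is continuous in the currents and is at most $\sum\beta(J_e)$. By uniform integrability, the upper limit is at most $\mathbb E[M^{-2}\log Z_M(\mathbf J)]+C/M$. The integrand is at most $\beta(\mathbf J_1)+\beta(\mathbf J_2)$, which is integrable. Let $M\to\infty$, using the reverse Fatou lemma and Lemma 3.

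(b) Take the complete cells of a randomly shifted $L$-grid, and discard those with nonzero divergence at an interior vertex. At all vertices that are not interior to a retained cell, restrict $\varphi-g_N$ to $[0,\delta]$. There are at most $2V_N/L+o(V_N)$ such vertices, and we take $\delta<1$.

Under this restriction the linear term is at least $\sum_eJ_e^N(\nabla_eg_N-\delta)$. Since $Y_L$ is decreasing in each variable, integration over the interior of a cell contributes at least $\exp Y_L(\nabla g_N+\delta)$. The edges outside the retained cells contribute at least $e^{-o(V_N)}$. Averaging over the shift, the lower limit is at least
$$\mathbb E\big[\mathbf J\cdot\mathbf u-\sigma_L(\mathbf u+(\delta,\delta))\big]-C\delta+\tfrac2L\log\delta.$$
Let $L\to\infty$ along the subsequence, and then $\delta\to0$. ∎

## 4. The annealed generating function and the proof of Theorem A

### 4.1 Three known identities

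Let $\Psi_\nu(x)$, for $\nu\in\mathbb C^q$ and $x\in\mathbb R^q$, be the $GL(q)$ Whittaker function of [OSZ, §2], in logarithmic coordinates. Its defining integral gives $\Psi_{\nu+(p,\dots,p)}=e^{-p\sum x_j}\Psi_\nu$. For real $\lambda$ it also gives $\overline{\Psi_{i\lambda}}=\Psi_{-i\lambda}$ and $|\Psi_{i\lambda}|\le\Psi_0$. For $b>0$ put
$$Q_b(x,y)=\exp\Big(b\sum_{j}(y_j-x_j)-\sum_{j\le q}e^{y_j-x_j}-\sum_{j<q}e^{x_{j+1}-y_j}\Big).$$
We use the following results.

1. **Eigenrelation** ([GLO, Cor. 2.2], after reversing the order of the coordinates). For $\lambda\in\mathbb R^q$,
$$\int\Psi_{i\lambda}(x)Q_b(x,y)\,dx=\prod_j\Gamma(b+i\lambda_j)\,\Psi_{i\lambda}(y).$$
2. **Plancherel theorem** (see [OSZ, §2]). The map $f\mapsto\int f\Psi_{i\lambda}\,dx$ is an isometry from $L^2(dx)$ into $L^2(s_q(\lambda)d\lambda)$, where
$$s_q(\lambda)=\frac1{(2\pi)^qq!}\prod_{j\ne j'}\Gamma(i\lambda_j-i\lambda_{j'})^{-1}.$$
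3. **Bump–Stade identity** ([OSZ, Cor. 3.5]). If $\operatorname{Re}(\nu_j+\nu'_{j'})>0$ for all $j,j'$, then
$$\int e^{-e^{-y_q}}\Psi_\nu(y)\Psi_{\nu'}(y)\,dy=\prod_{j,j'}\Gamma(\nu_j+\nu'_{j'}).$$

Iterating the eigenrelation gives, for the $l$-fold composition $Q_b^l$,
$$\int\Psi_{i\lambda}(x)Q_b^l(x,y)\,dx=\Big(\prod_j\Gamma(b+i\lambda_j)\Big)^l\Psi_{i\lambda}(y).\tag{4.1}$$
This is the counterpart of the annealed generating function in [BPZ, Prop. 3.2]. Indeed, by [COSZ], $\Gamma(b)^{-q}Q_b(x,y)\Psi_0(x)/\Psi_0(y)$ is the transition density of the geometric RSK shape when one layer of weights with parameter $b$ is added and averaged out.

The function $Q_b^l(\cdot,y)$ is bounded and integrable, and (4.1) converges absolutely. Apply the Plancherel theorem to this function. Then multiply by $e^{-p\sum y_j-e^{-y_q}}$, with $p>0$, and integrate in $y$ using Tonelli's theorem and the Bump–Stade identity. With $\ell$ as in Lemma 2, we obtain
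$$\begin{aligned}A&:=\iint Q_b^l(x,y)^2\,e^{-p\sum y_j-e^{-y_q}}\,dx\,dy\\&=\frac{\Gamma(p)^q}{(2\pi)^qq!}\int_{\mathbb R^q}\exp\Big(p\sum_{j\ne j'}\kappa_p(\lambda_j-\lambda_{j'})+2l\sum_j\ell(\lambda_j)\Big)d\lambda.\end{aligned}\tag{4.2}$$
Here
$$\kappa_p(\lambda)=\frac1p\log\Big|\frac{\Gamma(p+i\lambda)}{\Gamma(i\lambda)}\Big|=\kappa(\lambda)-\frac\pi p\int_0^pc_a(\lambda)\,da+O(p),\tag{4.3}$$
with an error uniform in $\lambda$.

Fix $B$, and write $P=P(B)$ and $f=f_B$. Take $q=l^2$ and $p=2P/l$, and let $l\to\infty$. We evaluate both sides of (4.2) on the exponential scale $2ql$.

### 4.2 The spectral side

We claim that
$$\frac{\log A}{2ql}\to\frac1P\Big(\int\ell f+\langle f,Kf\rangle\Big).\tag{4.4}$$
The prefactor in (4.2) is $e^{O(q\log q)}$, which is negligible. The lower bound follows from (4.3) and Jensen's inequality, taking the $\lambda_j$ independent with density $f/P$.

For the upper bound, put $\tilde\kappa=\kappa-\frac\pi p\int_{p^2}^pc_a\,da$ and $\nu=\frac Pq\sum_j\delta_{\lambda_j}$. Then $\kappa_p\le\tilde\kappa+O(p)$ and $|\tilde\kappa(0)|=O(l\log l)=o(q)$. So the exponent in (4.2) is at most
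$$\frac{2ql}P\Big[\int\ell\,d\nu+\int\tilde\kappa*\nu\,d\nu+o(1)\Big].$$
The quadratic form of $\tilde\kappa$ is nonpositive on $\nu-f$, which has mass zero. Also $\tilde\kappa*f-Kf\to0$ uniformly, since $f$ is uniformly continuous. Hence, uniformly in $\lambda$, the bracket is at most
$$\int(\ell+2Kf)\,d\nu-\langle f,Kf\rangle+o(1).$$

Let $c=\max(\ell+2Kf)$. The function $\ell+2Kf-c$ is nonpositive and tends to $-\infty$ linearly. So $\int e^{2l(\ell+2Kf-c)}d\lambda\le C$, and the upper limit in (4.4) is at most $(Pc-\langle f,Kf\rangle)/P$. By Lemma 2, $Pc=\int(\ell+2Kf)f$. This proves (4.4).

### 4.3 The interface side

The integrand of $Q_b^l$ lives on the strip with vertices $(j,d)$, where $1\le j\le q$ and $0\le d\le l$. The values at $d=0$ are $x$, and those at $d=l$ are $y$. The map $(j,d)\mapsto(j,j+d)$ embeds the strip in $\mathbb Z^2$. Let $G$ consist of two copies of the strip, glued along $d=0$ and $d=l$. It has $2ql$ vertices.

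For $0\le d<l$, put the following currents on each copy. They are positive for large $l$.

| Edge | Direction | Current |
|---|---|---|
| $(j,d+1)\to(j+1,d)$, $j<q$ | 1 | $Pj/q$ |
| $(j,d)\to(j,d+1)$, $j<q$ | 2 | $b+P(j-1-d)/q$ |
| $(q,d)\to(q,d+1)$ | 2 | $b+P(d+1)(q-1)/q$ |

On each copy, the net inflow is $-b$ at $d=0$ and zero for $0<d<l$. At $d=l$ it is $b-p/2$ for $j<q$, and $b+(q-1)p/2$ for $j=q$. Therefore
$$\sum_eJ_e\nabla_e\varphi=2b\sum_j(y_j-x_j)-p\sum_j(y_j-y_q).$$
Integrating out $y_q$ gives $A=\Gamma(pq)Z_G(J)$, and $\log\Gamma(pq)=o(ql)$.

The currents converge locally to $(Ps,b+Ps)$, with $s$ uniform on $(0,1)$. Uniform integrability holds because $\log s$ is integrable and the $2l$ edges with $j=q$ carry currents $O(l)$.

For smooth $u:[0,1]\to\mathbb R^2$, define on both copies
$$g(j,d)=q\int_0^{j/q}(u_1+u_2)\,ds+d\,u_2(j/q).$$
Its increments are $u(j/q)+O(1/l)$. Step functions and smoothing show that $\int_0^1\sigma^*(Ps,b+Ps)\,ds$ is the supremum over such $u$ of $\int_0^1[(Ps,b+Ps)\cdot u-\sigma(u)]\,ds$. So the two parts of Lemma 4 give
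$$\frac{\log A}{2ql}\to\frac1P\int_0^P\sigma^*(y,b+y)\,dy.\tag{4.5}$$

### 4.4 Conclusion

Compare (4.5) with (4.4) and (2.6), and differentiate in $B$. For $\theta=b>0$ we obtain
$$\sigma^*(J)=SR+W\qquad\text{at}\qquad J=J(\theta,B):=\Big(\frac{S-\theta}2,\frac{S+\theta}2\Big).\tag{4.6}$$
By symmetry and continuity, (4.6) holds on all of $\mathbb H$.

For each $\theta$, the function $S(\theta,\cdot)$ increases from $|\theta|$ to $\infty$ with positive derivative. This follows from Lemmas 1 and 2, using $|\partial_\theta S|\le1$ for $\theta=0$. So $J(\theta,B)$ is a diffeomorphism from $\mathbb H$ onto $(0,\infty)^2$. Since $SR'+\partial_BW=0$, we have $d\sigma^*=R\,dS+w\,d\theta$. That is,
$$\nabla\sigma^*(J)=(R-w,R+w).\tag{4.7}$$

Legendre duality now gives $\sigma(R-w,R+w)=\theta w-W$. The function $R$ is an increasing bijection from $(0,\infty)$ to $\mathbb R$. Each $w(\cdot,B)$ is an increasing bijection of $\mathbb R$, by $v>0$ and (2.4). So this formula determines $\sigma$ on all of $\mathbb R^2$, independently of the subsequence. Theorem A is proved. ∎

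We record one consequence. By convexity, (3.2) and Lemma 1(b), for $B\ge1$,
$$S(0,B)\le\sigma(R+1,R+1)-\sigma(R,R)\le2e^{R+2}-2R\le CB.$$
Hence
$$S\le C(1+|\zeta|)\quad\text{on }\mathbb H.\tag{4.8}$$

## 5. Construction of the limit shape

Put $h=n+m-2k$. The equations $\nabla\Phi=0$ read
$$n\,v(\theta)=m\,v(\mu-\theta),\qquad h=n\,T(\theta)+m\,T(\mu-\theta).\tag{5.1}$$
In the next lemma we normalize $n+m=1$ and let $(n,h)$ range over the whole plane. The condition $0<k<\min(n,m)$ defines the open triangle $\Delta=\{|n-m|<h<1\}$.

**Lemma 5.** For $(n,h)\notin\Delta$, the function $\Phi$ has no critical point. For $(n,h)\in\Delta$ it has exactly one. This point $\zeta$ is nondegenerate, depends smoothly on $(n,h)$, and satisfies $|\zeta|\le C/h$. It leaves every compact subset of $\mathbb H$ as $(n,h)\to\partial\Delta$.

*Proof.* Each $\zeta\in\mathbb H$ solves (5.1) for exactly one pair $(n,h)$, and this pair has $0<n<1$ and $h\le1$. We first show that the pair accumulates only on $\partial\Delta$ when $\zeta$ leaves compact sets. By Lemma 1, the possibilities along subsequences are as follows.

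- If $B\to0$ and $\theta\to\theta_0\in(0,\mu)$, then $h\to1$.
- If $B\to0$ and $\theta\to\theta_0\notin[0,\mu]$, then $h-|n-m|\to0$.
- If $B\to0$ and $\theta\to0$ or $\mu$, then $(n,h)\to(0,1)$ or $(1,1)$, respectively.
- If $|\zeta|\to\infty$, then $n-m$ and $h$ are $O(1/|\zeta|)$.

The last case also gives the bound $|\zeta|\le C/h$.

The function $\Phi$ is analytic and satisfies $\mathcal L\Phi=0$. It is not constant: otherwise the first equation in (5.1) at $\theta=\mu/2$ would force $n=m$, and then $v(0)=v(\mu)$, which is false. So at a critical point, the lowest nonconstant Taylor term is a harmonic polynomial of some degree $d\ge2$. Every zero of $\nabla\Phi$ is therefore isolated and has index $1-d\le-1$.

By the first paragraph, the zeros stay in a compact set when $(n,h)$ ranges over a compact set disjoint from $\partial\Delta$. Hence the total index is constant on each of the two components of $\mathbb R^2\setminus\partial\Delta$.

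In the exterior the total index is $0$, since there are no zeros for $h>1$. So there are no zeros anywhere in the exterior. There are none for parameters on $\partial\Delta$ either, because a zero of nonzero index persists under perturbation.

In $\Delta$, take $n=m$. Then (5.1) forces $\theta=\mu/2$ and $h=T(\mu/2,B)$. By Lemma 1, $T(\mu/2,\cdot)$ decreases strictly from $1$ to $0$, so there is exactly one zero. There $\partial_\theta^2\Phi=-\partial_\theta v(\mu/2)>0$, so $d=2$. The total index is therefore $-1$ throughout $\Delta$, which means that there is exactly one zero and it is nondegenerate.

Smoothness follows from the implicit function theorem. The last assertion holds because there are no zeros for parameters on $\partial\Delta$. ∎

The monotonicity of $T(\mu/2,\cdot)$ also proves (1.4). The critical value $X$ is homogeneous of degree one and symmetric in $n$ and $m$.

Now let $0<s\le t<1$, and take
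$$k=s,\qquad n=1-t+s,\qquad m=1,\qquad h=2-s-t.$$
Let $(\theta,B)$ be the critical point, and define the vector field $J(s,t)=J(\theta,B)$ by (4.6). Extend it to $s>t$ by reflection in the diagonal. Since we differentiate $\Phi$ at a critical point, only its explicit dependence on $(s,t)$ matters. This gives
$$\nabla\xi=(R-w,R+w)=\nabla\sigma^*(J)\qquad(s<t).\tag{5.2}$$
By symmetry, $\nabla\xi=\nabla\sigma^*(J)$ also for $s>t$.

Call a reflection-symmetric vector field *admissible* if it has the following two properties.

- Its components lie in $(0,C/h]$.
- For $s\le t$ it equals $\frac12(-\partial_t\Lambda,\partial_s\Lambda)$. Here $\Lambda$ is smooth on $\{0<s\le t<1\}$ and continuous on the closed triangle minus $(1,1)$. It equals $\mu s$ on the diagonal and $0$ on the other two sides.

The choice $\Lambda^0=\mu s(1-t)/(1-s)$ gives an admissible field $J^0$. Its components are at least $\mu/2$ times the distance to the boundary of the square.

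**Lemma 6.** The field $J$ is admissible, $\xi\in\mathcal A$, and $\sigma(\nabla\xi)$ is integrable.

*Proof.* The bound on $J$ follows from (4.8) and Lemma 5. Put
$$\Lambda=n\,S(\theta,B)-S(\mu-\theta,B)-h\theta+\mu.$$
Since $\partial_\theta S=T$ and $\partial_BS=v/R'$, equations (5.1) say that this expression is also critical in $(\theta,B)$. Hence $\partial_s\Lambda=S+\theta$ and $\partial_t\Lambda=\theta-S$, as required.

On the diagonal, $\theta=\mu/2$ and $\Lambda=\mu s$. As $(s,t)$ tends to a point of the other two sides other than $(1,1)$, Lemma 5 shows that $B\to0$ with $\theta$ bounded. Also $\theta\le\mu/2$, by (5.1) and $n\le m$. So by Lemma 1(c),
$$\Lambda=n\big[S(\theta)-\theta T(\theta)\big]-\big[S(\mu-\theta)+\theta T(\mu-\theta)\big]+\mu\to0.$$
Thus $J$ is admissible.

On the diagonal, $1-s=T(\mu/2,B)$ and $\xi(s,s)=-2(1-s)R-2w(\mu/2,B)$. We examine the two ends.

- As $s\to0$, we have $B\to0$, $s=O(B^2)$ and $R=O(1/B)$. So $\xi(s,s)\to-2\psi(\mu/2)$, which is Seppäläinen's constant.
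- As $s\to1$, we have $B\to\infty$, $1-s=O(1/B)$ and $R=O(\log B)$. By (2.4) and Lemma 1(b), $0\le w(\mu/2,B)\le(\mu/B)\,w(B,B)=O(B^{-1}\log B)$. So $\xi(s,s)\to0$.

By (5.2), Lemma 1(b) and Lemma 5, both partial derivatives of $\xi$ are at most $C+\log(1/h)$. Hence, for $s<t$,
$$\xi(t,t)-\epsilon(s)\le\xi(s,t)\le\xi(s,s)+\epsilon(s),\qquad\epsilon(s)=\int_0^{2-2s}(C+|\log y|)\,dy.$$
So $\xi$ is bounded and tends to $0$ at $(1,1)$.

The positive parts of the partial derivatives are integrable. Since $\xi$ is bounded, integration along lines shows that the negative parts are integrable too. Finally, $-2|\nabla\xi|\le\sigma(\nabla\xi)\le C/h$ by (3.2). ∎

## 6. Proofs of Theorems B and C

### Step 1. Discrete currents

Identify the vertex $(i,j)$ with the square $[\frac{i-1}N,\frac iN]\times[\frac{j-1}N,\frac jN]$. Discretize a vector field by assigning to each edge the mean normal component over the corresponding common side. Write $Z^N(\cdot)$ for the resulting partition function on the $N\times N$ box.

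Let $\tilde J$ be admissible. Its fluxes are differences of values of $\Lambda/2$. So the discrete net outflow is $0$ off the diagonal, and $\mu$ at $(i,i)$ for $i<N$. Thus
$$\sum_e\tilde J_e\nabla_e\varphi=-\mu\sum_i\big(\varphi(i,i)-\varphi(N,N)\big).\tag{6.1}$$
By (1.2), the increments of $\varphi_N$ have the Gibbs law associated with $Z^N(\tilde J)$, and
$$Z^N(\tilde J)=\Gamma(\mu)^{N^2}/\Gamma(\mu N).\tag{6.2}$$

Passing to the limit in (6.1) gives, for smooth $g$,
$$\int\tilde J\cdot\nabla g=-\mu\int_0^1\big(g(s,s)-g(1,1)\big)\,ds.\tag{6.3}$$
By dilation and mollification, this extends to Lipschitz $g$, because $\tilde J$ is integrable. It also extends to $g\in\mathcal A$ vanishing near $(1,1)$, because $\tilde J$ is bounded away from that point.

### Step 2. $\xi$ is the unique minimizer

Let $\chi_\delta=\min(1,(h/\delta-1)_+)$. Then $\int|J||\nabla\chi_\delta|\le C$. For $g\in\mathcal A$, apply (6.3) to $\chi_\delta g$. Since $g\to0$ at $(1,1)$, we obtain
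$$\lim_{\delta\to0}\int\chi_\delta\,J\cdot\nabla g=-\mu\int_0^1g(s,s)\,ds.$$

By (5.2), $\sigma^*(J)=J\cdot\nabla\xi-\sigma(\nabla\xi)$. Since $\sigma^*$ is bounded below, monotone convergence gives
$$\int\sigma^*(J)=-\mathcal E[\xi]<\infty.\tag{6.4}$$
In the same way, for every $g\in\mathcal A$,
$$\mathcal E[g]-\mathcal E[\xi]=\int\big[\sigma(\nabla g)+\sigma^*(J)-J\cdot\nabla g\big]\ge0.$$
Equality forces $\nabla g=\nabla\sigma^*(J)=\nabla\xi$ almost everywhere, and hence $g=\xi$.

### Step 3. Matching bounds

Let $E$ be a smooth vector field with compact support in the open square, and let $|\varepsilon|$ be small. The currents $(1-\delta)J+\delta J^0+\varepsilon E$ have the same discrete divergence as $J+\varepsilon E$. They are at most $C/h$, and at least a positive multiple of the distance to the boundary. So Lemma 4(a) applies to them. Use the convexity of $\sigma^*$ and let $\delta\to0$ to obtain
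$$\limsup N^{-2}\log Z^N(J+\varepsilon E)\le\int\sigma^*(J+\varepsilon E).\tag{6.5}$$
For $\varepsilon=0$, by (6.2) and (6.4), this says that $\log\Gamma(\mu)\le-\mathcal E[\xi]$.

For the other direction, let $z_0=(\frac12,\frac12)$ and
$$g(z)=(1-\delta)^{-1}\xi\big(z_0+(1-\delta)(z-z_0)\big).$$
This function is Lipschitz and piecewise smooth. For any $\mu'>0$, apply Lemma 4(b) with the currents $(\mu'/\mu)J^0$ and the functions $Ng(\cdot/N)$. Use (6.2) and (6.3) with parameter $\mu'$, and let $\delta\to0$ using Lemma 6. This gives
$$\log\Gamma(\mu')\ge-\int\sigma(\nabla\xi)-\mu'\int_0^1\xi(s,s)\,ds.$$
Equality holds at $\mu'=\mu$, so the derivatives in $\mu'$ agree there. Therefore
$$\int\sigma^*(J)=\log\Gamma(\mu),\qquad\int_0^1\xi(s,s)\,ds=-\psi(\mu).\tag{6.6}$$

We have
$$\mathbb E\exp\Big(\varepsilon\sum_eE_e\nabla_e\varphi_N\Big)=\frac{Z^N(J+\varepsilon E)}{Z^N(J)}.$$
By Jensen's inequality, (6.5), (6.6) and (5.2),
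$$\limsup\ \varepsilon N^{-2}\sum_eE_e\,\mathbb E\nabla_e\varphi_N\le\varepsilon\int E\cdot\nabla\xi+O(\varepsilon^2).$$
Taking both signs of $\varepsilon$ gives
$$N^{-2}\sum_eE_e\,\mathbb E\nabla_e\varphi_N\to\int E\cdot\nabla\xi.\tag{6.7}$$

### Step 4. Two elementary estimates

Let $n,m\le N$. Changing one $\log\omega(i,j)$ by $y$ changes $\log\tau$ by at most $|y|$. The Efron–Stein inequality therefore gives
$$\operatorname{Var}\log\tau(k;n,m)\le CN^2.\tag{6.8}$$

Next, $\mathbb E\log\tau(k;n,m)$ changes by at most $CN$ when one of its arguments changes by $1$. To see this, consider any sum of at most $4^N$ terms, each a product of at most $2N$ distinct weights or inverse weights. Its expected logarithm is at most $CN$, by Jensen's inequality applied to its moment of order $\min(1,\mu/2)$.

- *Changing $n$.* In (1.1), separate the last row $i=n-k$ of the array. Summing over that row without regard to the others gives the upper bound. Fixing it to be identically $k$ gives the lower bound.
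- *Changing $m$.* This is symmetric, since (1.1) is invariant in law under $n\leftrightarrow m$.
- *Changing $k$.* Removing the top path bounds $\tau(k;n,m)$ above by $\tau(k-1;n,m-1)$ times a one-path partition function. Restricting (1.1) to $a\le k-1$ bounds it below by a translate of the sum for $(k-1;n-1,m-1)$. Now use the first two cases.

### Step 5. Proof of Theorem B

Put
$$F_N(k,n)=N^{-2}\,\mathbb E\log\tau(\lfloor kN\rfloor;\lfloor nN\rfloor,N),\qquad\xi_N(s,t)=N^{-1}\,\mathbb E\varphi_N(\lceil sN\rceil,\lceil tN\rceil).$$
By Step 4, along a subsequence $F_N$ converges uniformly on $\{0\le k\le n\le1\}$ to a Lipschitz function $F$, and $\xi_N$ converges weak-$*$ in $L^\infty$. By (6.7) and summation by parts, the limit of $\xi_N$ is $\xi+c$ for some constant $c$.

The definition of $\varphi_N$ gives $\partial_kF=X(k,n,1)+c$ almost everywhere. Since $F(0,n)=0$, and $X(k,n,1)$ is bounded and continuous,
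$$F(k,n)=\int_0^kX(k',n,1)\,dk'+ck$$
everywhere. But $\tau(N;N,N)$ is the product of all the weights, so $F(1,1)=-\psi(\mu)$. By (6.6), $c=0$.

Hence the full sequences converge. Symmetry and homogeneity extend the convergence of the means to all $n$ and $m$. Almost sure convergence follows from (6.8), Chebyshev's inequality and the Borel–Cantelli lemma. ∎

### Step 6. Proof of Theorem C

By Step 2, only the convergence at a point remains. Differentiate $Z^N(J)$ under the change of variables $\varphi(i,j)\mapsto\varphi(i,j)+\varepsilon(i+j)$. Together with (6.1), this gives
$$\sum_e\mathbb E\,e^{\nabla_e\varphi_N}=\sum_eJ_e=\mu N(N-1).$$

Let $z=(\lceil sN\rceil,\lceil tN\rceil)$. For small $\delta$, let $A^\pm$ be the average of $\varphi_N$ over the box $z\pm\{0,\dots,\lfloor\delta N\rfloor\}^2$. Sums of $\varphi_N$ along diagonals are differences of two values of $\log\tau$. So by (6.8) and Step 5, $A^\pm/N$ converges in $L^1$ to the average of $\xi$ over $(s,t)\pm[0,\delta]^2$.

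Join $z$ to a uniformly random point of the upper box by an up-right path that stays within distance $2$ of the straight segment. The path uses an edge $e$ with probability $p_e\le C/(1+\operatorname{dist}(e,z))$. Hence $\sum_ep_e^{3/2}\le C\sqrt{\delta N}$. By Hölder's inequality and $y_+^3\le6e^y$,
$$\mathbb E\big(A^+-\varphi_N(z)\big)_+\le\Big(\sum_ep_e^{3/2}\Big)^{2/3}\Big(6\sum_e\mathbb Ee^{\nabla_e\varphi_N}\Big)^{1/3}\le C\delta^{1/3}N.$$
In the same way, $\mathbb E(\varphi_N(z)-A^-)_+\le C\delta^{1/3}N$. Let $N\to\infty$ and then $\delta\to0$, using the continuity of $\xi$. ∎
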